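\documentclass{article}
\usepackage{amsmath,amssymb}
\title{Coloring finite sets and embedding reflexive spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ee}{\varepsilon}
\newcommand{\oo}{\omega}
\newcommand{\kk}{\kappa}
\newenvironment{pf}{\noindent{\bf Proof}\ }{\hfill$\square$\bigskip}

\begin{document}
\maketitle

\begin{abstract}
Every weakly compactly generated Banach space, in particular every reflexive space, of density at most $2^\oo$ embeds into $\ell_\infty$ with distortion 3. Every such space of density at most $\oo_n$ embeds into $c_0(\oo_n)$ with distortion $48n+24$. The space $\ell_\infty$ has no uniform or coarse embedding into any $c_0(\Gamma)$.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Kalton proved in \cite{K} that a Banach space with an unconditional basis of size at most $2^\oo$ is Lipschitz equivalent to a subset of $\ell_\infty$, whereas $C[0,\oo_1]$ does not even embed into $\ell_\infty$ uniformly. This left open whether every reflexive space of density at most $2^\oo$, or more generally every weakly compactly generated (WCG) one, has a Lipschitz embedding into $\ell_\infty$ (see \cite{GLZ} for a survey). We prove that it does, with distortion 3. The bound on the density is necessary, as $|\ell_\infty|=2^\oo$.The same method extends Aharoni's theorem \cite{A} that separable spaces have Lipschitz embeddings into $c_0$. It is known that $\ell_p(\oo_\oo)$, for $1\le p<\infty$, and $C[0,\oo_1]$ embed into no $c_0(\Gamma)$ \cite{PR,PHK}. After the work of Avart, Komj\'ath and R\"odl \cite{AKR} on $\ell_1(\oo_n)$, H\'ajek, Johanis and Schlumprecht \cite{HJS} showed that $L_p(\mu)$, $1\le p<\infty$, embeds into some $c_0(\Gamma)$ if and only if its density is less than $\oo_\oo$. We show that every WCG space of density less than $\oo_\oo$ embeds, and we characterize the embeddable WCG spaces of arbitrary density by a linear inequality.

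Finally we prove in ZFC that $\ell_\infty$ embeds into no $c_0(\Gamma)$. This follows from \cite{PR} if $2^\oo>\oo_\oo$, since $\ell_\infty$ contains $\ell_1(2^\oo)$. As far as we know it was open otherwise, and so were the two embedding problems, even for reflexive spaces of density $\oo_1$.

Our tools for the positive results come from Komj\'ath and Shelah \cite{KS}. They color the finite subsets of $\oo_n$ so that two sets of the same color are isomorphic and have their common points in the same positions. They amalgamate only over roots that are closed under a countable set mapping $\Phi$, and they obtain $\Phi$ by choosing at most $n$ points that determine a finite set up to countably many possibilities. We color the supports of vectors in this way, and enlarge $\Phi$ so that restriction to a root is a contraction. The exact count in \cite{KS} is obtained by historic forcing, but the properties needed here hold in ZFC. The negative result has a different source. It adapts the interlacing arguments of \cite{PHK} and \cite{K}, with Baire category in $\oo^\oo$ taking the place of $\oo_1$.
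\bigskip

\noindent{\bf Notation}
Banach spaces are real and infinite-dimensional. A space is WCG if it is the closed linear span of a weakly compact set. Reflexive spaces are WCG. A map $E$ is an embedding with distortion $K$ if
$\|u-v\|/K\le\|Eu-Ev\|\le\|u-v\|$ for all $u,v$.
It is a uniform embedding if it is injective and both $E$ and $E^{-1}$ are uniformly continuous. It is a coarse embedding if, on any set of pairs, $\|Eu-Ev\|$ is bounded exactly when $\|u-v\|$ is. We write $[S]^{<\oo}$ for the family of finite subsets of $S$, and $d(v,S)$ for the distance from $v$ to $S$. Balls are closed.

\section{The $\ell_\infty$ result}

\begin{thm}
Every WCG Banach space of density at most $2^\oo$ embeds into $\ell_\infty$ with distortion $3$.
\end{thm}

The following preparations are also used in Section 2, so for the moment $X$ is a WCG space of any density $\kk$. By the theorem of Amir and Lindenstrauss \cite{AL}, there are nonzero vectors $e_\xi$ $(\xi<\kk)$ with dense linear span in $X$ such that
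\begin{equation}\label{null}
\{\xi:|\phi(e_\xi)|\ge\delta\}\ \text{ is finite for all }\phi\in X^*,\ \delta>0 .
\end{equation}

Let $Z$ be the set of finitely supported functions $z:\kk\to\mathbb Q$, and put $|z|_1=\sum_\xi|z(\xi)|$. For $A\subseteq\kk$, let $z_A\in Z$ agree with $z$ on $A$ and vanish elsewhere. We also write $z$ for the vector $\sum_\xi z(\xi)e_\xi$. These vectors are dense in $X$. Restrictions and supports always refer to the function. For each $z\in Z$ fix $\phi_z\in X^*$ with $\|\phi_z\|\le1$ and $\phi_z(z)=\|z\|$.

A {\sl set mapping} $\Phi$ assigns a countable set $\Phi(s)\subseteq\kk$ to every $s\in[\kk]^{<\oo}$. A set $C\subseteq\kk$ is {\sl closed} if $\Phi(s)\subseteq C$ for all finite $s\subseteq C$. Intersections of closed sets are closed. If $s$ is finite, the least closed set $\cl(s)$ containing $s$ is countable.

Call $\Phi$ {\sl norming} if $\{\xi:\phi_z(e_\xi)\ne0\}\subseteq\Phi(\supp z)$ for all $z\in Z$. The set on the left is countable by (\ref{null}), and only countably many $z$ have a given support. So every set mapping can be enlarged to a norming one. Fix a norming $\Phi$. The first lemma is the usual way of obtaining projections in a WCG space.

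\begin{lem}\label{proj}
If $C$ is closed and $z\in Z$, then $\|z_C\|\le\|z\|$.
\end{lem}
\begin{pf}
The functional $\phi=\phi_{z_C}$ vanishes at $e_\xi$ for $\xi\notin C$. Hence $\|z_C\|=\phi(z_C)=\phi(z)\le\|z\|$.
\end{pf}

\begin{lem}\label{color}
There is $F:[\kk]^{<\oo}\to\oo$ such that $F(H)=F(H')$ implies $|H|=|H'|$, and the increasing bijection $\pi:H\to H'$ has the following properties.
\begin{itemize}
\item[(a)] If $\pi$ fixes every point of $\Delta\subseteq H$, then it fixes every point of $\cl(\Delta)\cap H$.
\item[(b)] If $\kk\le2^\oo$, then $\pi$ fixes every point of $H\cap H'$.
\end{itemize}
\end{lem}
\begin{pf}
For every finite $s$ fix an injection $j_s:\cl(s)\to\oo$. If $\kk\le 2^\oo$, also fix distinct sequences $r_\xi:\oo\to 2$ $(\xi<\kk)$.

Given $H=\{\xi_1<\dots<\xi_m\}$, record $m$. For every $I\subseteq\{1,\dots,m\}$ and every $i\le m$, put $s=\{\xi_p:p\in I\}$ and record either the number $j_s(\xi_i)$ or the fact that $\xi_i\notin\cl(s)$. If $\kk\le2^\oo$, also record $(r_{\xi_1}|l,\dots,r_{\xi_m}|l)$, where $l$ is least such that these restrictions are distinct. There are countably many possible records. Number them, and let $F(H)$ be the number of the record of $H$.

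For (a), let $\xi\in\cl(\Delta)\cap H$. The set $\Delta$ occupies the same positions in $H$ and $H'$. So $\pi(\xi)\in\cl(\Delta)$ and $j_\Delta(\pi(\xi))=j_\Delta(\xi)$, which gives $\pi(\xi)=\xi$. For (b), if $\xi\in H\cap H'$, then $\xi$ and $\pi(\xi)$ are elements of $H'$ with $r_\xi|l=r_{\pi(\xi)}|l$, so they are equal.
\end{pf}

For the rest of this section $\kk\le2^\oo$. Let $x,y\in Z$ and let $\ee>0$ be rational. Let $W$ be the finite set of all functions $x-y_A$ and $x_A-y$, where $A\subseteq\kk$. Put
$$
H=\supp x\cup\supp y\cup
\bigl\{\xi:\ |\phi_w(e_\xi)|\,(|x|_1+|y|_1)>\ee\ \text{ for some }w\in W\bigr\}.
$$
This set is finite by (\ref{null}).
\bigskip

\noindent{\bf Definition} The {\sl color} of $(x,y,\ee)$ consists of $\ee$, the number $F(H)$, the values of $x$ and of $y$ listed along $H$, and the integer parts of the numbers $\|x_A-y\|/\ee$ for $A\subseteq H$. Here each $A$ is described by the positions it occupies in $H$.
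\bigskip

There are countably many colors.

\begin{lem}\label{far}
If $(x,y,\ee)$ and $(x',y',\ee)$ have the same color, then
$$\|x-y\|\le3\|x-y'\|+4\ee .$$
\end{lem}
\begin{pf}
Let $H$ and $H'$ be the sets belonging to the two triples, and put $\Delta=H\cap H'$. By Lemma \ref{color}(b), $\Delta$ is the set of fixed points of $\pi$. Hence $x'_\Delta=x_\Delta$ and $y'_\Delta=y_\Delta$, and Lemma \ref{color}(a) gives $\cl(\Delta)\cap H=\Delta$. Note also that $|x'|_1=|x|_1$ and $|y'|_1=|y|_1$.

Put $w=x-y_\Delta$. Then $x-y'=w-(y'-y'_\Delta)$. The support of $y'-y'_\Delta$ misses $H$, so $|\phi_w(y'-y'_\Delta)|\le\ee$. Applying $\phi_w$ to $x-y'$ we obtain
\begin{equation}\label{one}
\|x-y_\Delta\|\le\|x-y'\|+\ee .
\end{equation}
Next put $w'=x'_\Delta-y'$. Then $x-y'=w'+(x-x_\Delta)$, and the support of $x-x_\Delta$ misses $H'$. Applying $\phi_{w'}$ we obtain $\|x'_\Delta-y'\|\le\|x-y'\|+\ee$. The colors agree and $\Delta$ occupies the same positions in $H$ and $H'$, so
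\begin{equation}\label{two}
\|x_\Delta-y\|\le\|x'_\Delta-y'\|+\ee\le\|x-y'\|+2\ee .
\end{equation}
Finally, $x_\Delta-y_\Delta=w_{\cl(\Delta)}$. By Lemma \ref{proj} and (\ref{one}),
\begin{equation}\label{three}
\|x_\Delta-y_\Delta\|\le\|x-y'\|+\ee .
\end{equation}
Since $x-y=(x-y_\Delta)+(x_\Delta-y)-(x_\Delta-y_\Delta)$, adding (\ref{one}), (\ref{two}) and (\ref{three}) proves the lemma.
\end{pf}

It remains to define the embedding. For each color $\tau$ that occurs, let $S_\tau\subseteq X$ consist of the middle terms of all triples of color $\tau$. Put
$$
(Ev)(\tau)=d(v,S_\tau)-d(0,S_\tau)\qquad(v\in X).
$$
Every coordinate is 1-Lipschitz and vanishes at $0$, so $E$ is a 1-Lipschitz map into $\ell_\infty$. If $(x,y,\ee)$ has color $\tau$, then $y\in S_\tau$, and Lemma \ref{far} gives
$$
\|Ex-Ey\|\ge d(x,S_\tau)\ge\frac{\|x-y\|-4\ee}{3}.
$$
As $\ee$ is arbitrary, $\|Ex-Ey\|\ge\|x-y\|/3$ for all $x,y\in Z$. By continuity this holds on all of $X$, which proves Theorem 1. \hfill$\square$

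\section{The $c_0$ result}

\begin{thm}
For $n<\oo$, every WCG Banach space of density at most $\oo_n$ embeds into $c_0(\oo_n)$ with distortion $48n+24$.
\end{thm}

A {\sl $\lambda$-partition} of a Banach space is a partition into nonempty pieces of diameter at most $\lambda$ such that every ball of radius 1 meets only finitely many pieces. The next lemma is a form of known results of Pelant \cite{P} and Swift \cite{S}. We include the proof, with a constant.

\begin{lem}\label{part}
Let $Y$ be a Banach space of density $\kk$.
\begin{itemize}
\item[(a)] If $Y$ has a $\lambda$-partition, then $Y$ embeds into $c_0(\kk)$ with distortion $4\lambda+8$.
\item[(b)] If $Y$ embeds uniformly or coarsely into some $c_0(\Gamma)$, then $Y$ has a $\lambda$-partition for some $\lambda$.
\end{itemize}
\end{lem}
\begin{pf}
(a) Every piece meets a ball of radius 1 about a point of a fixed dense set, so there are at most $\kk$ pieces. For $m\in\mathbb Z$ and a piece $P$ with $d(0,P)\ge2$ put
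$$(Ev)(m,P)=\max\{0,\ 2^m-d(v,2^mP)\}.$$
These functions are 1-Lipschitz and at most $2^m$. For fixed $v$ and $m$ only finitely many of them are nonzero, and none is if $2^m\ge\|v\|$. So $E$ is a 1-Lipschitz map into $c_0(\kk)$.

Let $u\ne v$ and $\|u\|\ge\|v\|$. Choose $m$ with
$$2^{m+1}(\lambda+2)\le\|u-v\|<2^{m+2}(\lambda+2),$$
and let $P$ be the piece containing $2^{-m}u$. Since $\|2^{-m}u\|\ge\lambda+2$, we have $d(0,P)\ge2$. Also $d(2^{-m}v,P)>1$. So the coordinates $(m,P)$ of $Eu$ and $Ev$ are $2^m$ and $0$, and $2^m>\|u-v\|/(4\lambda+8)$.

(b) Classify the vectors $u\in c_0(\Gamma)$ by rounding every coordinate of $u/2$ towards zero to an integer. The classes have diameter at most 4. In the ball of radius 1 about $u$, every coordinate $i$ with $|u(i)|<1$ is rounded to $0$. The other coordinates are finite in number, and each has finitely many roundings. So this is a 4-partition.

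If $E$ is a uniform or coarse embedding, there are $a,b,\delta>0$ such that $\|u-v\|\le\delta$ implies $\|Eu-Ev\|\le a$, and $\|Eu-Ev\|\le4a$ implies $\|u-v\|\le b$. Pulling the above partition back by $v\mapsto E(\delta v)/a$ gives a $(b/\delta)$-partition of $Y$.
\end{pf}

We return to $X$, $\kk$ and $Z$ as in Section 1, with no restriction on $\kk$.
\bigskip

\noindent{\bf Definition} A set mapping {\sl has constant $K$} if
$$
\|z-z_{C_1\cap\dots\cap C_m}\|\le K\max_i\|z-z_{C_i}\|
$$
for all $z\in Z$, all $m\ge1$, and all closed sets $C_1,\dots,C_m$.

\begin{lem}\label{skel}
If $\kk\le\oo_n$, there is a norming set mapping with constant $n$.
\end{lem}
\begin{pf}
We first recall the function of \cite[Lemma 1]{KS}. It assigns to every $H\in[\oo_n]^{<\oo}$ a set $\gamma^n(H)\subseteq H$ of size at most $n$, and takes each value only countably many times. Let $\gamma^0(H)=\emptyset$. To pass from $n$ to $n+1$, fix injections $\varphi_\alpha:\alpha\to\oo_n$ for $\alpha<\oo_{n+1}$. Put $\gamma^{n+1}(\emptyset)=\emptyset$, and if $\alpha=\max H$ put
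$$
\gamma^{n+1}(H)=\{\alpha\}\cup\varphi_\alpha^{-1}\bigl[\gamma^n(\varphi_\alpha[H\cap\alpha])\bigr].
$$
This set determines $\alpha$ and $\gamma^n(\varphi_\alpha[H\cap\alpha])$, so by induction it leaves only countably many possibilities for $H$.

We may therefore choose a norming $\Phi$ such that $H\subseteq\Phi(\gamma^n(H))$ for all $H\in[\kk]^{<\oo}$. Let $C_1,\dots,C_m$ be closed, with intersection $D$. Discard sets as long as this does not change the intersection, the empty intersection being $\kk$. Then for every $i$ there is a point $\xi_i$ that belongs to all the remaining sets except $C_i$.

Suppose that more than $n$ sets remain, and let $H$ be the set of these points. Some $\xi_i$ is not in $\gamma^n(H)$. Then $\gamma^n(H)\subseteq C_i$, and as $C_i$ is closed, $H\subseteq C_i$. This contradicts $\xi_i\notin C_i$. So we may assume $m\le n$. Now
$$
z-z_D=\sum_{i=1}^m\,(z-z_{C_i})_{C_1\cap\dots\cap C_{i-1}},
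$$
and by Lemma \ref{proj} the $i$th term has norm at most $\|z-z_{C_i}\|$.
\end{pf}

\begin{lem}\label{main}
If some norming set mapping has constant $K$, then $X$ has a $(12K+4)$-partition.
\end{lem}
\begin{pf}
Take $F$ from Lemma \ref{color} for this set mapping. The {\sl type} of $z\in Z$ consists of $F(\supp z)$ and the values of $z$ listed along its support. Number the types by natural numbers, and let $c(z)$ be the number of the type of $z$. For $v\in X$ choose $z(v)\in Z$ with $\|v-z(v)\|\le2$ and with $c(z(v))$ as small as possible.

For $z\in Z$, let $D(z)$ be the intersection of all closed sets $C$ with $\|z-z_C\|\le6$, and put $z^*=z_{D(z)}$. The set $C=\kk$ qualifies. As $\supp z$ is finite, finitely many of these sets already have an intersection with the same trace on $\supp z$. Hence $\|z-z^*\|\le6K$. Put $v$ and $v'$ in the same piece if $z(v)^*=z(v')^*$. The pieces have diameter at most $2(2+6K)$.

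Suppose that the ball of radius 1 about $u$ contains points $v_0,v_1,\dots$ from different pieces, and write $z^i=z(v_i)$. Take $z\in Z$ with $\|u-z\|\le1$. Then $\|v_i-z\|\le2$, so $c(z^i)\le c(z)$ for every $i$. By thinning out we may assume that all $z^i$ have the same type. Thinning again, we may assume that for each position $p$, the $p$th element of $\supp z^i$ either does not depend on $i$ or is different for different $i$. Let $\Delta$ be the set of the elements of the first kind.

The function $w=z^i_\Delta$ does not depend on $i$. By (\ref{null}) the vectors $z^i$ converge weakly to $w$. Since $\|z^i-u\|\le3$, we get $\|w-u\|\le3$, and so $\|z^i-w\|\le6$.

For $j\ne i$, the increasing bijection from $\supp z^i$ to $\supp z^j$ has $\Delta$ as its set of fixed points. By Lemma \ref{color}(a), $\cl(\Delta)\cap\supp z^i=\Delta$, that is, $z^i_{\cl(\Delta)}=w$. It follows that $D(z^i)\subseteq\cl(\Delta)$. Thus every $(z^i)^*$ is a restriction of $w$. There are only finitely many of these, which contradicts the choice of the points $v_i$.
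\end{pf}

Lemmas \ref{skel} and \ref{main} give a $(12n+4)$-partition of $X$ when $\kk\le\oo_n$. Theorem 2 now follows from Lemma \ref{part}(a). \hfill$\square$
\bigskip

The condition in Lemma \ref{main} is also necessary, whatever the density.

\begin{thm}
For a WCG space $X$ of density $\kk$ the following are equivalent.
\begin{itemize}
\item[(a)] $X$ embeds into $c_0(\kk)$ with finite distortion.
\item[(b)] $X$ embeds uniformly or coarsely into some $c_0(\Gamma)$.
\item[(c)] Some norming set mapping has a finite constant.
\end{itemize}
If $X$ has finite cotype, they hold if and only if $\kk<\oo_\oo$.
\end{thm}
\begin{pf}
Clearly (a) implies (b), and (c) implies (a) by Lemmas \ref{main} and \ref{part}. Assume (b) and take a $\lambda$-partition. For each piece $P$ choose $r(P)\in Z$ within distance 1 of a point of $P$. Choose a norming $\Phi$ such that $\supp r(P)\subseteq\Phi(\supp z)$ whenever $z\in Z$ and $P$ meets the ball of radius 1 about $z$. This is possible because each $z$ contributes only finitely many points.

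Let $C_1,\dots,C_m$ be closed, with intersection $D$, and suppose that $\|z-z_{C_i}\|\le1$ for all $i$. The piece $P$ containing $z$ meets the ball of radius 1 about each $z_{C_i}$. So $\supp r(P)\subseteq D$, and by Lemma \ref{proj},
$$
\|z-z_D\|\le\|z-r(P)\|+\|(r(P)-z)_D\|\le2\lambda+2 .
$$
Scaling $z$ by rationals shows that $\Phi$ has constant $2\lambda+2$.

In the last statement one direction is Theorem 2. The other is of the kind proved in \cite{HS,HJS}, and follows quickly from (c). Kuratowski's theorem (see \cite{EHMR}) says that if $G$ assigns a countable set to every $(k-1)$-element subset of $\oo_k$, then some $k$-element set $H\subseteq\oo_k$ satisfies $\xi\notin G(H\setminus\{\xi\})$ for all $\xi\in H$. Suppose that $\kk\ge\oo_\oo$ and that (c) holds with constant $K$. Apply the theorem to $G=\cl$, and put $C_\xi=\cl(H\setminus\{\xi\})$ for $\xi\in H$.

Choose rationals $q_\xi$ with $1/2\le\|q_\xi e_\xi\|\le1$, and let $z=\sum_{\xi\in H}\pm q_\xi e_\xi$ with arbitrary signs. Then $\|z-z_{C_\xi}\|\le1$ for each $\xi\in H$, while $\bigcap_{\xi\in H} C_\xi$ misses $H$. So $\|z\|\le K$ for all choices of signs. As $k$ is arbitrary, $X$ does not have finite cotype.
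\end{pf}

In particular, a superreflexive space embeds into some $c_0(\Gamma)$ if and only if its density is less than $\oo_\oo$.

\section{The negative result}

\begin{thm}
For no set $\Gamma$ is there a uniform or a coarse embedding of $\ell_\infty$ into $c_0(\Gamma)$.
\end{thm}

For $\sigma\in\oo^{<\oo}$ and $h\in\oo^\oo$ put
$$
[\sigma,h]=\{f\in\oo^\oo:\ \sigma\subseteq f\text{ and }f(n)\ge h(n)\text{ for all }n\ge|\sigma|\}.
$$
These sets form a base of the dominating, or Hechler, topology on $\oo^\oo$, to which all category notions below refer. Every nonempty open set contains sets $[\sigma,h]$ with $\sigma$ arbitrarily long. If the sets $[\sigma_i,h_i]$ decrease and the lengths $|\sigma_i|$ strictly increase, then $\bigcup_i\sigma_i$ belongs to all of them. So no nonempty open set is meager.
\bigskip

\noindent{\bf Definition} A {\sl tree of height $m$} is a nonempty set $T$ of sequences of elements of $\oo^\oo$, of length at most $m$ and closed under initial segments, such that $T(t)=\{f:t^\frown f\in T\}$ is nonmeager for every $t\in T$ of length less than $m$. Its {\sl branches} are its members of length $m$. Subtrees are required to be trees of the same height.

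The tree is {\sl uniform} if there are $\sigma_1,\dots,\sigma_m\in\oo^{<\oo}$ with $|\sigma_1|\ge\dots\ge|\sigma_m|$ such that, for every $t\in T$ of length $i-1<m$, all members of $T(t)$ extend $\sigma_i$, and $T(t)$ meets $[\sigma_i,h]$ for every $h$.

\begin{lem}\label{tree}
If the branches of a tree are colored with countably many colors, then it has a uniform subtree whose branches all have the same color.
\end{lem}
\begin{pf}
We use induction on the height $m$, the case $m=0$ being trivial. For each $f\in T(\emptyset)$ apply the inductive hypothesis to the tree above $f$. This gives a subtree, a color, and sequences $\sigma_2,\dots,\sigma_m$. The color and the sequences are the same for all $f$ in some nonmeager set $A$.

Let $A_\sigma=\{f\in A:\sigma\subseteq f\}$, and let $A'$ be $A$ minus the union of all the meager sets $A_\sigma$. Then $A'$ is nonmeager, so it is dense in some $[\sigma_1,h_0]$. If $m>1$ we may take $|\sigma_1|\ge|\sigma_2|$. For every $h$, the set $A_{\sigma_1}$ meets $[\sigma_1,\max(h,h_0)]$. It is nonmeager, because it meets $A'$. Take $A_{\sigma_1}$ as the first level, and above each of its members take the subtree already chosen.
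\end{pf}

By Lemma \ref{part}(b), Theorem 4 follows if we show that $\ell_\infty(\oo\times\oo)$ has no $\lambda$-partition. Suppose that it has one, and fix an integer $k>\lambda$. Let $T$ be the tree of height $2k$ whose branches are the sequences $b=(b_1,\dots,b_{2k})$ with $b_1\le\dots\le b_{2k}$ pointwise. For a branch $b$ define two vectors by
\begin{align*}
u_b(n,l)&=|\{1\le i\le k:\ l<b_{2i}(n)\}|,\\
v_b(n,l)&=|\{1\le i\le k:\ l<b_{2i-1}(n)\}|.
\end{align*}
If $b$ and $b'$ satisfy $b_1\le b'_2\le b_3\le b'_4\le\dots\le b_{2k-1}\le b'_{2k}$, then $v_b\le u_{b'}\le v_b+1$, so
\begin{equation}\label{inter}
\|u_{b'}-v_b\|\le1 .
\end{equation}
Let $P(b)$ be the piece containing $u_b$. Let $N(b)<\oo$ be the number of pieces that meet the ball of radius 1 about $v_b$.

\begin{lem}\label{down}
Let $1\le i\le2k$. If $P(b)$ depends only on $b_1,\dots,b_i$ on some subtree of $T$, then it depends only on $b_1,\dots,b_{i-1}$ on some subtree of $T$.
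\end{lem}
\begin{pf}
Let $S$ be the given subtree. By Lemma \ref{tree} we may assume that $S$ is uniform, with sequences $\sigma_1,\dots,\sigma_{2k}$, and that $N(b)=N$ for all its branches. As branches are increasing, $\sigma_{j-1}(n)\le\sigma_j(n)$ for $1<j\le 2k$ and $n<|\sigma_j|$. Each node of length $i$ determines a piece. We claim that the immediate successors of a node $t$ of length $i-1$ determine at most $N$ pieces.

Otherwise take $N+1$ successors that determine different pieces. We extend them to branches $b^0,\dots,b^N$ simultaneously, level by level. At level $j>i$, let $h$ be the pointwise maximum of $b^0_{j-1},\dots,b^N_{j-1}$, and choose every $b^p_j$ in $[\sigma_j,h]$. Then $b^q_{j-1}\le b^p_j$ for all $p,q$. At places $n\ge|\sigma_j|$ this holds by the choice of $h$. At places $n<|\sigma_j|$ the two functions agree with $\sigma_{j-1}$ and $\sigma_j$ respectively, because $|\sigma_{j-1}|\ge|\sigma_j|$.

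The same inequalities hold for $1<j\le i$, since there the entry $b^q_{j-1}$ belongs to $t$ and so equals $b^p_{j-1}$. By (\ref{inter}), all the vectors $u_{b^p}$ lie in the ball of radius 1 about $v_{b^0}$. They belong to $N+1$ different pieces, contradicting $N(b^0)=N$.

By the claim, every node of length $i-1$ has a nonmeager set of successors that determine the same piece. Keep these successors, together with everything above them, and delete the others.
\end{pf}

Starting with $T$ and $i=2k$, repeated use of Lemma \ref{down} gives a subtree on which $P(b)$ is constant. By Lemma \ref{tree} we may take it to be uniform. Let $b$ be one of its branches, and choose a second branch $b'$ with $b'_1\in[\sigma_1,b_{2k}+1]$. For $n=|\sigma_1|$ and $l=b_{2k}(n)$ we have $u_b(n,l)=0$ and $u_{b'}(n,l)=k$. So one piece has diameter at least $k>\lambda$. This contradiction proves Theorem 4. \hfill$\square$

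\end{document}
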